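# The Bernstein theorem for Lipschitz special Lagrangian graphs fails in dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a real-analytic, nonquadratic entire solution of the special Lagrangian equation on $\mathbb R^5$ with bounded Hessian. Consequently the Bernstein theorem for semiconvex solutions holds exactly in dimensions $n\le4$. This answers a question raised by Yuan in 2002.

## 1. Introduction

The special Lagrangian equation
$$\sum_{i=1}^n\arctan\lambda_i(D^2u)=\Theta \tag{1}$$
says that the graph of $Du$ is calibrated in $\mathbb C^n$ [HL]. Yuan proved that smooth entire solutions are quadratic if they are convex [Y1], or if $|\Theta|>(n-2)\pi/2$ [Y2]. His idea was to rotate $\mathbb C^n$ to obtain a better graph representation. He also proved rigidity for semiconvex solutions (Hessian bounded below) when $n=3$, and asked about higher dimensions [Y1].

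The best previous results on this question are the following.

* Rigidity holds for $n=4$, by Nadirashvili–Vlăduţ [NV]; see [M].
* In all dimensions it holds under quantitative restrictions on the Hessian [JX, TW, WY, D, OY, MSh].
* Nonquadratic entire solutions are known, for example [W, L]. To my knowledge, none is semiconvex.
* Bhattacharya–Orriols–Skorobogatova [BOS] constructed, with computer assistance, a *singular* homogeneous $C^{1,1}$ solution on $\mathbb R^5$. See [DG] for solutions with several singular points.

A singular cone does not settle the Bernstein problem. One must smooth it while keeping it a Lipschitz graph, and viscosity solutions of (1) can fail to be $C^1$ [MSa]. We prove the following.

**Theorem 1.** *There is a real-analytic, nonquadratic $u:\mathbb R^5\to\mathbb R$ with $\sup|D^2u|<\infty$ that solves (1) with $\Theta=0$.*

**Corollary 2.** *There is $\varepsilon_0>0$ such that (1) has a smooth nonquadratic entire solution with bounded Hessian whenever $n\ge5$ and $|\Theta|<(n-5)\pi/2+\varepsilon_0$. Thus the Bernstein theorem for semiconvex solutions, or for solutions with bounded Hessian, holds if and only if $n\le4$.*

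The corollary follows by applying a small rotation $z\mapsto e^{it}z$ and adding a quadratic in the remaining variables.

**Method.** We use the $SO(3)$ symmetry of [NTV, BOS] to reduce to a surface in $\mathbb C^2$, in the spirit of [HsL]. We then change the graph representation twice; the second change, like that of [Y2], involves a unitary rotation.

1. Dividing by the rotations $z\mapsto e^{it}z$ and by dilations gives a Monge–Ampère equation for a convex function, which we can solve.
2. We project onto a complex line rotated by a fixed element of $U(2)$. The Jacobian of this projection obeys a minimum principle, and this bounds the slope in the original coordinates.

Besides standard elliptic theory and geometric measure theory, we use two results.

**(G)** [G] On a compact Riemannian surface with smooth boundary, consider $\det\nabla^2G=F(x,\nabla G)$, where $F>0$ is smooth and $\sqrt F$ is convex in the gradient. Given a smooth locally strictly convex subsolution $\underline G$, there is a smooth locally strictly convex solution $G\ge\underline G$ with the same boundary values.

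**(R)** [BOS, Theorem 1.1] A $C^{1,1}$ solution of (1) in dimension five is smooth outside a locally finite set.

We do not use the computer-assisted part of [BOS]. All numerical inequalities below can be checked with a calculator.

## 2. Reduction to a Monge–Ampère equation

Identify $\mathbb R^5$ with the traceless symmetric $3\times3$ matrices and $\mathbb R^2$ with the diagonal ones. Up to a common factor, the eigenvalue differences are
$$\alpha_1=\tfrac12(z_1+\sqrt3z_2),\qquad \alpha_2=z_1,\qquad \alpha_3=\tfrac12(z_1-\sqrt3z_2).$$
Let $\mathcal C=\{x\in\mathbb R^2:\alpha_1,\alpha_3>0\}$. For an $SO(3)$-invariant $u$, the Hessian eigenvalues at $x\in\mathcal C$ are those of $D^2(u|_{\mathbb R^2})$ together with the three numbers $\alpha_j(Du)/\alpha_j(x)$.

On $\mathbb C^2$ put $\theta_j=\arg\alpha_j$ and $f=\sum\log\alpha_j=\log m+i\varphi$. Call an oriented Lagrangian surface *reduced* if $e^{i\varphi}dz_1\wedge dz_2$ restricts to its area form $dA$. Invariant solutions of (1) with $\Theta=0$ correspond to reduced graphs $z=x+iDu(x)$ with $|\varphi|<\pi$.

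Write $\alpha_1=e^{k+w/2}$ and $\alpha_3=e^{k-w/2}$, where $w=\xi-i\omega$. Set
$$\gamma=\arg\cosh(w/2),\qquad \mathcal W=e^{5k}\cosh(w/2),\qquad \psi=\arg\mathcal W=\varphi+\theta_1+\theta_3 .$$
The coordinates $(\xi,\omega)$ are invariant under $z\mapsto\lambda z$, $\lambda\in\mathbb C^*$. Throughout,
$$r=-\xi,\quad \varrho=e^{-r},\quad C=\cosh r,\quad S=\sinh r,\quad c=-\cos\omega,\quad s=\sin\omega,$$
$$U=\tfrac12\log(C-c)-\tfrac52\log(2C-c),\quad W=U_\omega,\quad P=U_\xi,\quad \Lambda=\frac{5\sqrt3}{2(2C-c)}.$$
Direct computation gives
$$e^f dz_1\wedge dz_2=-\tfrac4{5\sqrt3}\,dw\wedge d\mathcal W,\qquad |z|^5=\mathrm{const}\cdot e^{-U}|\mathcal W|, \tag{2}$$
$$\vartheta:=5\operatorname{Im}\frac{\langle dz,z\rangle}{|z|^2}=d\psi-W\,d\xi+P\,d\omega,\qquad d\vartheta=-\tfrac25\Lambda^2d\xi\wedge d\omega. \tag{3}$$

Let $\hat g=e^{2U}(d\xi^2+d\omega^2)$. A graph $\omega(\xi)$ of inclination $\psi$ has $\hat g$-curvature $e^{-U}K$, where
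$$K=W\cos\psi-P\sin\psi-\frac{d}{d\xi}\sin\psi. \tag{4}$$
By (2) and (3), reduced cones correspond to $\hat g$-geodesics of inclination $\psi$.

Now let $G(\xi,\omega)$ have nonzero gradient and positive $\hat g$-Hessian $\hat\nabla^2G$. Suppose that, in coordinates,
$$\det\hat\nabla^2G=\Lambda^2|\nabla G|^2. \tag{5}$$
Define a surface $\Sigma_G$ by $\mathcal W=G_\omega-iG_\xi$. Then $X=(\cos\psi,\sin\psi)$ is tangent to the level curves of $G$, and $Y=(-\sin\psi,\cos\psi)=\nabla G/|\nabla G|$. In this frame,
$$\frac{\hat\nabla^2G}{|\nabla G|}=\begin{pmatrix}K&N\\N&H\end{pmatrix},\quad K=U_Y-\psi_X,\quad N=-U_X-\psi_Y,\quad H=\frac{\Lambda^2+N^2}K,$$
$$d(\log|\nabla G|-U)=NX^\flat+HY^\flat. \tag{6}$$
Since $\vartheta=-KX^\flat-NY^\flat$, we get $d(|z|^2\vartheta)=0$, so $\Sigma_G$ is Lagrangian. Also $dw\wedge d\mathcal W=\Delta G\,d\xi\wedge d\omega$. Hence **$\Sigma_G$ is reduced**, and $m\,dA=\mathrm{const}\cdot\Delta G\,d\xi\,d\omega$.

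Write the exterior derivative of the right side of (6) as $\mathcal Q[\psi]\,d\xi\wedge d\omega$. Where $K>0$, the quasilinear operator $\mathcal Q$ is elliptic, with principal part $(H\psi_{XX}-2N\psi_{XY}+K\psi_{YY})/K$. Every local solution of $\mathcal Q[\psi]=0$ with $K>0$ comes from such a $G$, by integrating (6).

All our objects are symmetric under $(\xi,\psi)\mapsto(-\xi,-\psi)$, that is, under $(z_1,z_2)\mapsto(\bar z_1,-\bar z_2)$. We therefore state pointwise estimates for $\xi\le0$. We always assume
$$0\le\omega\le\omega_1:=\arccos(-0.85)=148.21\ldots^\circ .$$

## 3. A geodesic and a convex foliation

We have $W=\frac sC w_0(\frac cC)$ and $P=\frac SCp_0(\frac cC)$, where
$$w_0(y)=\frac{3-4y}{2(2-y)(1-y)},\qquad p_0(y)=\frac{8-9y}{2(2-y)(1-y)}.$$
On $[-1,0.85]$ one has $w_0\le0.77$ and $1\le p_0\le2.34$, and $p_0\ge1.4$ wherever $w_0\ge0$. Since $2.31\sqrt{1-4\varrho^2/9}<2.4-0.4\varrho^2$, it follows that
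$$W\cos\psi-P\sin\psi<\tfrac23\varrho\qquad\text{if }\ \sin\psi\ge\tfrac23\varrho,\ \ 0\le\psi\le\tfrac\pi2. \tag{7}$$

**Lemma 3.** *There is an even geodesic graph $\omega_*(\xi)$, $\xi\in\mathbb R$, along which*
$$0\le\sin\psi\le\min(\tfrac23\varrho,\tfrac58S)\le7^{-1/2},\qquad 96.7^\circ+\psi\le\omega_*\le\omega_1,$$
*and $c\le0.82$ when $C\ge1.15$.*

*Proof.* Primes denote $d/dr$, and $\varepsilon=C-1$. We solve
$$\omega'=-\tan\psi,\qquad \psi'=P\tan\psi-W,\qquad \psi(0)=0,\quad c(0)=c_0\in[\tfrac34,0.85],$$
as long as $0\le\sin\psi\le\frac23\varrho$. In this region $\omega-\arcsin(\frac23\varrho)$ is nondecreasing.

*Step 1: $\sin\psi\le\frac58S$.* Only $r\le\log2$, that is $\varepsilon\le\frac14$, matters. At a point of equality,
$$(\sin\psi)'\le\tfrac58\cdot2.34\,S^2/C+(0.611-4.5\varepsilon)_+<\tfrac58C.$$
This proves the claim. It follows that $\sec^2\psi\le\frac76$, and that $c\ge\frac12$ for $r\le\log2$.

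*Step 2: a comparison curve on $r\le\log2$.* Put $R=0.9+7\varepsilon$. Define $\bar\omega(0)=\omega_1$ and $-\bar\omega'=\tan\bar\psi=\bar sS/R$. The function $y=0.85-\bar c$ satisfies
$$0.2775/R\le dy/d\varepsilon\le(0.2775+1.7y)/R.$$
Thus $y\le0.31\varepsilon$. Substituting this back gives $\bar c\ge0.848-\varepsilon/4$. The lower bound gives $\bar c\le0.82$ at $\varepsilon=0.15$. Next,
$$\bar\psi'=\frac{\bar s\cos^2\bar\psi}{R^2}\big(CR-(7-\bar c)S^2\big)\le\frac{\bar s}{R^2}(CR-6S^2).$$
When the bracket is negative, this uses $7S^2-CR\le R^2/2$. Along the comparison curve, $P\tan\bar\psi-W=\bar s\Phi/R$, where
$$\Phi=\frac{R-S^2}{2(C-\bar c)}-\frac{5(R-2S^2)}{2(2C-\bar c)}$$
is increasing in $\bar c$. At $\bar c=0.848-\varepsilon/4$, the product $2(2C-\bar c)(C-\bar c)(R\Phi-CR+6S^2)$ equals
$$0.0023328+0.5898528\,\varepsilon+\varepsilon^2(1.940892-21.2005\,\varepsilon+66.125\,\varepsilon^2)>0.$$
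Hence $\bar\psi'<P\tan\bar\psi-W$.

For $\frac12\le c\le0.85$ we have $P_\omega\tan\bar\psi\le1.1S\cdot0.69S\le0.9r^2$ and
$$-W_\omega=\frac{1-Cc}{2(C-c)^2}+\frac{5(2Cc-1)}{2(2C-c)^2}\le\frac1{0.3+r^2}+\frac43.$$
Put $d=\bar\omega-\omega$ and $\eta=\psi-\bar\psi$. Wherever $d\ge0$, we obtain
$$d'=\tan\psi-\tan\bar\psi,\qquad \eta'>Pd'-(\tfrac{14}3-3.3r^2)d. \tag{8}$$

*Step 3: if $c_0=0.85$, then $\psi$ does not return to zero.* Let $\lambda=\frac67(\frac1r-\frac85r)$. Since $P\ge\frac67r$ on $(0,\log2]$,
$$\lambda'+\tfrac76\lambda^2-P\lambda+\tfrac{14}3-3.3r^2<0.$$
By (8), the inequalities $\eta>\lambda d>0$, which hold for small $r$, persist up to $r=\log2$. There $\lambda>0.28$ and $\sin\bar\psi>\frac5{18}\bar s$, so
$$\sin\psi>\tfrac5{18}\bar s+0.26\,d\ge\tfrac59s\varrho.$$

We claim that $\sin\psi>\frac59s\varrho$ persists for $\varrho\le\frac12$. In that range $c\ge\sin(16.4^\circ+\arcsin\frac23\varrho)\ge\varrho$. At a point of equality we need
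$$W\cos\psi<\sin\psi\,(P+1-\tfrac59c\varrho\sec\psi).$$
With $q=\varrho^2$ and $y=c\varrho$, it suffices that
$$\frac{2+2.5q}{1+q-y}-\frac{1.3+0.5q}{1+q-2y}<1-0.6y.$$
Clearing denominators, this becomes
$$0.3-0.7q-q^2-(0.9-0.3q+0.6q^2)y+(3.8+1.8q)y^2-1.2y^3>0.$$
Since $q\le\min(y,\frac14)$ and $y\le0.425$, the left side is at least $0.3-1.85y+3.29y^2>0$.

*Step 4: shooting.* For $c_0=\frac34$, $\psi$ becomes negative at once. Leaving through $\psi=0$ is an open condition on $c_0$, and it fails at $0.85$. Let $c_*>\frac34$ be the least value at which it fails.

The corresponding trajectory has $\psi>0$ for $r>0$, because $\psi=\psi'=0$ would give $\psi''=-W_r<0$. If it reached $\sin\psi=\frac23\varrho$, it would cross transversally by (7). Nearby trajectories would then do the same, contradicting minimality. So it stays in the region forever, and it defines $\omega_*$.

*Step 5: $\omega_*\le\bar\omega$ for $r<0.6$.* If $c_*=0.85$, use Step 3. Otherwise $d(0)>0$. The function $\lambda=5r/(1-r^2/0.36)$ satisfies
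$$\lambda'>1.04(\lambda^2+2.34r\lambda)+\tfrac{14}3.$$
Since $\sec^2\bar\psi\le1.04$, (8) preserves $\eta+\lambda d\ge0$ and $d>0$. The bound $c\le0.82$ now follows from Step 2 and monotonicity. ∎

As $\xi\to-\infty$, we have $W=\frac32e^\xi s+O(e^{2\xi})$ and $P=2+O(e^\xi)$. Hence, with derivatives,
$$\omega_*=\omega_\infty+\tfrac12e^\xi\sin\omega_\infty+O(e^{2\xi}).$$
Let $\Gamma_t$ be the graph of $t\omega_*$, $0\le t\le1$. On $\Gamma_t$,
$$|K|\lesssim\min(t,1-t)e^\xi,\qquad K=\tfrac32e^\xi(\sin t\omega_\infty-t\sin\omega_\infty)+O(e^{2\xi}). \tag{9}$$

**Lemma 4.** *$K>0$ on $\Gamma_t$ for $0<t<1$.*

*Proof.* Fix $\xi$. The function $K/(t\cos\psi)$ vanishes at $t=1$. At any zero, its $t$-derivative is at most $-t^{-2}\mathcal N$, where
$$\mathcal N=W\cos2\psi-\omega W_\omega+\omega P_\omega\tan\psi.$$
It suffices to show that $\mathcal N>0$.

If $c/C\le\frac12$, then $P_\omega\ge0$, $W>0$ and $w_0'/w_0\le0.27$. Lemma 3 gives $\tan\psi/\omega\le\min(0.2,0.41S)$. Using $1-\omega\cot\omega\ge\omega^2/3$,
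$$\frac{\mathcal N}{\omega^2W}\ge\frac13-\frac{0.27}C-2\min(0.2,0.41S)^2>0.$$

If $c/C\ge\frac12$, then $Z=-\partial_c(W/s)>0$ and $P_\omega\ge-sSZ$. Since $S\tan\psi\le\frac13$,
$$\mathcal N\ge(W/s)(s\cos2\psi+\omega c)+\omega s(s-\tfrac13)Z.$$
This is positive if $W\ge0$. Otherwise $y=c/C\in(\frac34,0.85]$, and
$$\frac{|W|}{sZ}=\frac{C(4y-3)(2-y)(1-y)}{6y-1-4y^2}\le0.074.$$
Then $\mathcal N/Z\ge-0.074\cdot2.73+0.25>0$. ∎

**Lemma 5.** *A geodesic graph over $\mathbb R$ with bounded slope and $0\le\omega\le\omega_*$ is $\Gamma_0$ or $\Gamma_1$.*

*Proof.* By (4), its slope is $O(e^{-|\xi|})$. Suppose $t=\sup\omega/\omega_*>0$, and put $d=t\omega_*-\omega\ge0$. If $d$ vanishes somewhere, Lemma 4 forces $t=1$, and then $d\equiv0$.

Otherwise $d\to0$ at one end, say $-\infty$. There $d_{\xi\xi}+(2+O(e^\xi))d_\xi\le O(e^\xi)d$. Integration gives $d_\xi\lesssim e^\xi\sup_{(-\infty,\xi]}d$. So $d$ vanishes near $-\infty$, a contradiction. ∎

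## 4. A confining region

Put
$$h=\tfrac12(\theta_3-\theta_2)=\tfrac\omega4-\tfrac\gamma2,\qquad B=\omega-h,\qquad\chi=h-\psi .$$
Then $0\le h\le B/3$, $5\varphi=B-3\chi$ and $\varphi+2\theta_1=-(B+\chi)$. By the sine rule,
$$|\alpha_1|:|\alpha_2|:|\alpha_3|=\sin2h:\sin(B+h):\sin(B-h).$$
We will confine our surfaces to the region
$$B+17\chi\le5\omega_1,\qquad B+\chi\le\omega_1,\qquad 4B+3\chi\le562^\circ. \tag{10}$$
The left sides are positive multiples of
$$I_a=(3a-4)B+(a+2)\chi=-5(a\theta_1+\theta_2+\theta_3)$$
for $a=\frac75,3,4$ respectively.

Write $b=-\cot B$, $\tau=\tan h$ and $T=\tan\chi$. Along a geodesic,
$$\frac{dB}{dh}=-\frac{b\tau^2+T}{\tau(1+bT)},\qquad\sum|\alpha_j|^2d\theta_j=0.$$
It follows that $dI_a/d\xi$ along a geodesic has the sign of
$$D_a=2(a+2)b\tau^2(1+\tau^2)(1+bT)-n_a(b\tau^2+T), \tag{11}$$
where $n_a=a(1+b^2\tau^4)+(a-4)\tau^2(1+b^2)$. Along a curve with $K\ge0$ and the same inclination, $dI_a/d\xi$ is at least as large.

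**Lemma 6.** *Consider a point of some $\Sigma_G$, or of a reduced cone, where $\omega>0$ and the first two inequalities of (10) hold. Suppose $dI_a=0$ there, and that one of the following holds:*

1. *$a=\frac75$ and $B+17\chi=5\omega_1$;*
2. *$a=3$, $B+\chi=\omega_1$ and $4B+3\chi\le562^\circ$;*
3. *$a=4$ and $4B+3\chi\ge562^\circ$.*

*Then $\Delta I_a>0$ at that point.*

*Proof.* Since $K\ge0$, we have $D_a\le0$. Put $\beta=2B-\pi$ and
$$\varpi=\frac{\alpha_1^2}{2\alpha_2\alpha_3}=-Ee^{-i\beta},\qquad \rho=|2+\varpi|,$$
$$E=\frac{2\tau^2(1+b^2)}{(1+\tau^2)(1-b^2\tau^2)}.$$
The quantity $E$ increases with $h$, so $E\le1/(4\cos\frac{2B}3)$ when $B<135^\circ$.

Choose real orthogonal coordinates with $\alpha_1=\zeta_1$ and $\alpha_2\alpha_3=(3\zeta_2^2-\zeta_1^2)/4$, and scale so that $|\zeta_1|=1$. Let $g=a\log\alpha_1+\log\alpha_2\alpha_3$ and $F=g''+g'\otimes g'$. Then
$$\zeta_1g_1=a-\varpi,\qquad\zeta_2g_2=2+\varpi,\qquad \zeta_1^2/\zeta_2^2=3\varpi/(2+\varpi),$$
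$$\zeta_1^2F_{11}=a(a-1)-(2a+1)\varpi,\quad \zeta_1\zeta_2F_{12}=a(2+\varpi),\quad\zeta_2^2F_{22}=2+\varpi .$$
At a critical point of $\operatorname{Im}g=-I_a/5$, the tangent plane is spanned by $v=\overline{g'}$ and $v^*=e^{-i\varphi}(-g_2,g_1)$. The mean curvature vector is $-i\nabla\varphi$. Therefore
$$|g'|^2\Delta\operatorname{Im}g=\operatorname{Im}\big[F(v,v)+F(v^*,v^*)\big]+(a-1)|g'|^2\operatorname{Im}\varpi=E\,L_a,$$
where
$$\begin{aligned}L_a={}&\sin\beta\,\big[a^2(a-4)+4a(a-1)E\cos\beta+(3a-9)E^2+(9a-3)E\rho\big]\\&-3(a+2)\big[a\sin2\chi-(a+1)E\sin(2\chi-\beta)\big].\end{aligned}$$
We must show that $L_a<0$.

*Case 1.* Here $B\le\frac34\omega_1$, $\tau^2\le0.571$ and $74.1^\circ\le2\chi\le87.2^\circ$. If $B\le90^\circ$, then $E\le\frac12$ and
$$L_a\le(5.096-9.76E)-13.7+24.48E<0.$$

Let $B>90^\circ$, and suppose $E>0.58$. Then $0.117<b<0.388$, $T<0.78$ and $\tau^2(2.45+5.1b^2)>1$. Hence $\tau^2>0.31$ and $n_a\le0.34+1.63b^2\le\min(0.6,3.1b)$. This gives the contradiction
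$$D_a/b\ge0.31(6.8\cdot1.31-0.6)-3.1\cdot0.78>0.$$
So $E\le0.58$. Using $\rho\le2-0.65E$ and $\cos2\chi\ge0.2317$,
$$\begin{aligned}L_a&\le\sin\beta\,(-5.096+15.77E-11.04E^2)+\sin2\chi\,(24.48E\cos\beta-14.28)\\&\le0.34\sin\beta-13.6(1-\cos\beta)-0.07<0.\end{aligned}$$

*Case 2.* Here $42.3^\circ\le\beta\le54.8^\circ$, $0.386\le b\le0.518$, $T\le0.756$, $bT\ge0.29$ and $\tau^2\le0.571$.

Suppose $E>\frac23$. Then $\tau^2(2+4b^2+b^2\tau^2)>1$, so $\tau^2>0.316$, $b\tau^2>0.145$ and $n_3\le2.69$. This gives the contradiction
$$D_3/(b\tau^2)\ge13.16\cdot1.29-2.69(1+0.756/0.145)>0.$$
So $E\le\frac23$. Since $L_3$ increases with $E$,
$$L_3/3\le9.34\sin\beta-15\sin2\chi+13.34\sin(2\chi-\beta),\qquad 2\chi=2\omega_1-\pi-\beta .$$
The right side decreases in $\beta$ and is less than $-1$ at $\beta=42.3^\circ$.

*Case 3.* Here $\beta\ge54.7^\circ$ and $h,\chi\le\omega_1-B\le30.85^\circ$. Taking $h=\omega_1-B$ shows that $E<\frac34$. Also $\chi>0$, because $T\le0$ and $b\tau<1$ would give $D_4>0$. Write
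$$L_4/3=E\sin\beta\,(16\cos\beta+E+11\rho-30)+\sin2\chi\,\big(30E(\cos\beta+T\sin\beta)-24\big).$$
The second bracket is at most $32E-24<0$. The first bracket increases with $\cos\beta$ and is convex in $E$. It is therefore at most $1.25-3.6E$, and it is nonpositive if $\beta\ge60^\circ$.

Only the case $E\le0.35$, $\beta\le60^\circ$ remains. There $\chi\ge27^\circ$, so $L_4/3\le0.11-10<0$. ∎

**Lemma 7.** *The inequalities (10) hold on $\Gamma_1$, and hold strictly on $\Gamma_t$ for $t<1$. In particular $\omega_\infty\le140.5^\circ$.*

*Proof.* The first two inequalities follow from $\chi\le h\le\omega/4$. The quantity $4B+3\chi=\frac{15}4\omega+\frac12\gamma-3\psi$ is strictly increasing in $t$, so it suffices to treat $\Gamma_1$.

At $r=0$ this quantity is less than $556^\circ$. If it ever exceeds $562^\circ$, Lemma 6 shows that it increases with $r$ from then on. Thus $D_4<0$ as $\tau\to0$. On $D_4=0$ we have $T=2b\tau^2+3b(1+2b^2)\tau^4+O(\tau^6)$, and the geodesic equations give
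$$\tau\,\frac{dD_4}{d\tau}=-(2+o(1))D_4+\big(24b(1+3b^2)+o(1)\big)\tau^4.$$
Since $b$ has a positive limit, a negative $D_4$ must be unbounded as $\tau\to0$. But $D_4\to0$ by (11). ∎

Set $\varphi_0=28.1^\circ$. We will also impose
$$\sin\psi\le\tfrac23\varrho+10^{-3},\qquad |\psi|<\tfrac\pi2. \tag{12}$$

**Lemma 8.** *If (10) and (12) hold and $\varphi=\varphi_0$, then $d\varphi/d\xi<0$ along any curve of inclination $\psi$ with $K\ge0$.*

*Proof.* We have $\chi=(B-140.5^\circ)/3$, and (10) gives $\chi\le0$.

Suppose $B\le90^\circ$. Then $\psi=(140.5^\circ-2\gamma)/3$ and $\gamma\le\min(\frac\pi4,\sqrt3\frac{1-\varrho}{1+\varrho})$. Using the first bound for $\varrho\le0.4$ and the second for $\varrho\ge0.4$, we get $\psi>\arcsin(\frac23\varrho)+1^\circ$. This contradicts (12).

So $b>0$, $|T|\le0.31$ and $b|T|\le0.1$. From $3h\le B$ we get $1-3\tau^2\ge-5b\tau^2$. Hence $-5b\tau^2-3b^2\tau^2\le n_1\le1$, and
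$$D_1\ge b\tau^2(5.4-1-1.55-0.3)>0.$$
Since $I_1=-5\varphi$, the lemma follows. ∎

## 5. Approximating surfaces

Fix $0<t_0<\frac12$ and $0.97<t_1<1$. We close the strip into a cylinder.

Choose a smooth function $\ell$ on $[-L-l,0]$ such that:

* $\ell(\xi)=\xi$ for $\xi\ge-L$, and $\ell+L$ is a fixed function of $\xi+L$;
* $\ell''$ is nonincreasing and $0\le\ell''\le\delta$;
* $\ell$ extends smoothly and evenly across $-L-l$.

Replace $\xi$ by $\ell(\xi)$ in $U$, $\Lambda$ and $\omega_*$, and reflect at both ends. The functions $B,h,\chi$ keep their original definitions. For $\xi\le-L$, the modified $\Gamma_t$ has
$$K=e^\ell\big[\tfrac32\sin t\omega_\infty-\tfrac t2(3\ell'^2+\ell'')\sin\omega_\infty+O(e^{-L})\big].$$
Fix $\delta$ small and then take $L$ large. Then $K>0$ on $\Gamma_t$ for all $t\in[t_0,t_1]$.

**Proposition 9.** *For large $L$, the modified equation (5) has a smooth, even, strictly convex solution without critical points between $\Gamma_{t_0}$ and $\Gamma_{t_1}$, with boundary values $0$ and $1$. For $-L\le\xi\le0$ it satisfies (10), (12) and*
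$$|\psi|\le44^\circ,\qquad|\varphi|\le\varphi_0,\qquad|\theta_j|\le89^\circ. \tag{13}$$

*Proof. Existence.* Consider the annulus between $\Gamma_{t_0}$ and $\Gamma_t$, where $t_0<t\le t_1$. For large $A$, an affine function $\underline G$ of $e^{A\omega/\omega_*}$ is a strictly convex subsolution with the required boundary values.

Replace $|\nabla G|_{\hat g}$ in the equation by a positive smooth convex function that agrees with it above $\min|\nabla\underline G|_{\hat g}$, and apply (G). The gradient of the solution points inward on $\Gamma_{t_0}$ and outward on $\Gamma_t$. Any critical point would be a nondegenerate minimum, so by Poincaré–Hopf there are none. The norm $|\nabla G|_{\hat g}$ increases along gradient lines, and it dominates $|\nabla\underline G|_{\hat g}$ on $\Gamma_{t_0}$. So $G$ solves (5).

The linearized equation has no zeroth-order term. Hence $G$ is unique, even, and depends smoothly on $t$.

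*Proof of (10).* We work on the half annulus $-L-l\le\xi\le0$. On its vertical sides $\psi=0$. With Lemma 7, this shows that (10) is strict on its whole boundary.

If $t$ is close to $t_0$, a geodesic pointing transversally toward $\Gamma_{t_0}$ reaches it, so by convexity $G$ initially decreases along it. Thus $\psi$ is close to the inclination of $\Gamma_{t_0}$, and (10) is strict everywhere.

Suppose equality occurs for a first value of $t$. Then one of the $I_a$ has an interior maximum. Lemma 6 excludes this for $\xi>-L$.

Suppose the maximum has $\xi\le-L$. Write the face of (10) that is touched as $\psi=\psi_b$, where
$$\psi_b=\mathrm{const}+c_1\omega+(1-c_1)h,\qquad c_1=\frac{3a-4}{a+2}>0.$$
At the touching point, $\psi_b\ge-44^\circ$, and $\psi_b$ is negative and bounded away from zero independently of $L$. Ellipticity gives $\mathcal Q[\psi_b]\le0$.

The function $\psi_b$ is harmonic, with conjugate $\psi^*=c_1\xi+O(e^\xi)$. Put $V=U+\psi^*$. In the frame determined by $\psi_b$ we have $K=V_Y$ and $N=-V_X$, and $e^{-\psi^*}Y^\flat$ is closed. Thus
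$$\mathcal Q[\psi_b]=e^{-\psi^*}X\mathcal E,\qquad\mathcal E=e^{\psi^*}(\Lambda^2+|\nabla V|^2)/V_Y .$$

Let $\mathcal E_0>0$ be the same expression for the unmodified data. We claim that $X\mathcal E_0>0$ at this point. Otherwise Cauchy–Kovalevskaya gives a local solution of the unmodified equation $\mathcal Q[\psi]=0$ that is tangent to $\psi_b$, with $D^2(\psi-\psi_b)\ge0$. This contradicts Lemma 6.

Finally $V=2\ell+c_1\xi+\mathrm{const}+O(e^{-L})$, where the error depends smoothly on $\ell$. Therefore
$$X\log\mathcal E=X\log\mathcal E_0+\frac{2\ell''\cos\psi_b}{2\ell'+c_1}+O(e^{-L})\big(|\ell-\xi|+|\ell'-1|+\ell''\big).$$
Monotonicity of $\ell''$ gives $|\ell-\xi|+|\ell'-1|\le(l^2+l)\ell''$. So $X\mathcal E>0$ for large $L$, a contradiction. This proves (10).

*The remaining bounds.* By (10), $\psi\ge-43.6^\circ$ and $\varphi\ge-26.2^\circ$. Follow a level curve from the left side, where $\psi=0$. By (4) and $K>0$, we have $\sin\psi\le O(e^{-L})$ up to $\xi=-L$. There $\varphi\le t_1\omega_\infty/5+o(1)<\varphi_0$.

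Now (7) preserves (12), and Lemma 8 preserves $\varphi\le\varphi_0$. Finally $\theta_1\le\theta_2\le\theta_3$, with $2\theta_1\ge-\omega_1-\varphi_0$ and $\theta_3=(\psi-\gamma)/5+\omega/2$. This gives (13). ∎

Let $\Sigma$ be the part of $\Sigma_G$ with $|\xi|\le L$. It is a reduced surface. By (2), (13) and convexity, there is an absolute constant $A_0$ such that
$$|z|^5\asymp e^{2|\xi|}|\nabla G|,\qquad G\lesssim G_\omega\asymp|\nabla G|,\qquad \partial_\omega(e^{A_0\omega}G_\omega)\ge0. \tag{14}$$

**Lemma 10.** *Uniformly in the remaining parameters:*

1. *$|z|\to0$ on $\Gamma_{t_0}$ as $t_0\to0$, locally uniformly in $\xi$.*
2. *$|z|\ge R(t_1)>0$ on $\Gamma_{t_1}$, where $R(t_1)\to\infty$ as $t_1\to1$.*
3. *The measure $m\,dA$ of $\Sigma\cap\{|z|\le R,\ j\le|\xi|\le j+1\}$ is at most $A(t_1)\min(R^5e^{-2j},e^j)$.*

*Proof.* Near a short arc of $\Gamma_0$ or $\Gamma_1$, use Fermi coordinates $(p,d)$ with $|p|<a$ and $0<d<d_0$. The metric is $(1+O(d^2))dp^2+\mathrm dd^2$. Put $\phi=\cos(\pi p/2a)$. For small $\alpha>0$, both functions
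$$F=d^{1+\alpha}/\phi\qquad\text{and}\qquad F=-d^{1-\alpha}\phi$$
satisfy $\det\hat\nabla^2F\le O(\alpha)|\nabla F|^2$. So they are strict supersolutions of (5), as are their positive multiples plus constants.

Near $\Gamma_0$, comparison gives $G\lesssim d^{1+\alpha}/\phi$. By (14), $|\nabla G|\lesssim t_0^\alpha$ on $\Gamma_{t_0}$, locally in $\xi$. This proves 1.

Near $\Gamma_1$, (14) bounds $1-G$ from below on $d=d_0$. Comparison gives $G\le1-\epsilon d^{1-\alpha}\phi+o(1)$ as $t_1\to1$, for a fixed $\epsilon>0$. By (14), $|\nabla G|\to\infty$ on $\Gamma_{t_1}$, locally uniformly. Also $|\nabla G|\gtrsim1$ on all of $\Gamma_{t_1}$. The first relation in (14) now gives 2.

For 3, put $v=(t_1\omega_*(\ell)-\omega)\cosh\ell$. For small $v_0$, the level curves with $0\le v\le v_0$ have $K\gtrsim1/\cosh\ell$. The function
$$(e^{-Av}-e^{-Av_0})/(1-e^{-Av_0})$$
has $N=O(1)$ and $H\gtrsim A\cosh\ell$ for large $A$, so it is a subsolution. Comparison and (14) give $|\nabla G|\le A(t_1)e^{|\xi|}$ on $\Sigma$.

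It remains to bound $\int\Delta G$ over the set in 3 by a multiple of $Q$, the supremum of $|\nabla G|$ on that set. Since $X$ and $\partial_\omega$ are uniformly transversal, and after enlarging $A_0$,
$$\Delta G\lesssim K|\nabla G|+\partial_\omega(e^{A_0\omega}G_\omega).$$
The second term integrates to $O(Q)$. So does the first, by the coarea formula: $G\lesssim Q$ on the set, and by (4) each level curve has bounded $\int K$ over a unit $\xi$-interval. ∎

## 6. The rotated Jacobian

Let $e_1,e_2$ be an oriented orthonormal tangent frame of $\Sigma$. For a traceless Hermitian matrix $\mathsf H$, put $j_{\mathsf H}=\operatorname{Im}\langle\mathsf He_1,e_2\rangle$. Up to a constant, this is the Jacobian of the projection onto an eigenline of $\mathsf H$. Set
$$\mu=1.62,\qquad\kappa=\frac{2\mu}{\sqrt3},\qquad J=j_{\mathsf H}\ \text{ for }\ \mathsf H=\begin{pmatrix}\kappa&-i\\i&-\kappa\end{pmatrix}.$$
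Write $J=j'+\kappa j''$, where $j'=(dx_1\wedge dx_2+dy_1\wedge dy_2)(e_1,e_2)$ and $j'^2+j''^2\le1$. Since $\kappa\tan\varphi_0<0.999$,
$$J\ge0,\ |\varphi|\le\varphi_0\ \Longrightarrow\ dx_1\wedge dx_2(e_1,e_2)=\frac{\cos\varphi+j'}2\ge\frac12\Big(\cos\varphi_0-\frac\kappa{\sqrt{1+\kappa^2}}\Big)>0. \tag{15}$$

Let $J_0=j_{\mathsf H}$ for the variable matrix $\mathsf H=zz^*-\frac12|z|^2I$. It vanishes exactly where $\mathbb Cz$ meets the tangent plane nontrivially. Since $(\xi,\omega)$ are coordinates on $\Sigma$, **$J_0$ never vanishes**.

**Lemma 11.** *There is an operator $\mathcal L=m^{-1}\operatorname{div}(m\nabla\,\cdot)+\mathcal V$ on $\Sigma$ such that $\mathcal LJ_0=0$ and $\mathcal LJ=-\mathcal S$, where*
$$\mathcal S=\operatorname{Re}\Big[e^{-i\varphi}\Big(\frac{1-i\mu}{\alpha_1^2}+\frac1{\alpha_2^2}+\frac{1+i\mu}{\alpha_3^2}\Big)\Big].$$

*Proof.* Use a frame that is normal at the point, so that $\partial_ke_i=i\sum_l h_{ikl}e_l$. The tensor $h$ is symmetric, with $h_{11k}+h_{22k}=-\varphi_k$. Put $p_k=h_{11k}-h_{22k}$ and $q_k=2h_{12k}$. Write $f_k=f'(e_k)$ and $f_{ik}=f''(e_i,e_k)$.

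For constant $\mathsf H$, write $\langle\mathsf He_1,e_2\rangle=\mathsf a+ij$ and $\langle\mathsf He_1,e_1\rangle=\mathsf n$. Then
$$j_k=p_k\mathsf a-q_k\mathsf n,\qquad \mathsf a_k=-p_kj,\qquad\mathsf n_k=q_kj.$$
Use the Codazzi equations and $\varphi_{ik}=\operatorname{Im}f_{ik}+\sum_l h_{ikl}(\log m)_l$. With $\mathcal V=|p|^2+|q|^2+\operatorname{Re}(f_{11}+f_{22})$, they give
$$\mathcal Lj=\operatorname{Im}\big[f''(\mathsf He_1,e_2)-f''(e_1,\mathsf He_2)\big]. \tag{16}$$
The bracket is complex bilinear and alternating in $e_1,e_2$. So it equals $e^{-i\varphi}$ times its value on the standard basis. Since $f''=-\sum_j\alpha_j\otimes\alpha_j/\alpha_j(z)^2$, we get $\mathcal LJ=-\mathcal S$.

For $J_0$, write $z=\sum Z_ke_k$. By homogeneity $f''(z,\cdot)=-f'$, so the right side of (16) is $\operatorname{Im}(\bar Z_2f_1-\bar Z_1f_2)$. The variation of $\mathsf H$ adds two terms. Since $m^{-1}\operatorname{div}(m\nabla z)=\sum\bar f_ke_k$, its weighted Laplacian contributes $\operatorname{Im}(f_1Z_2-f_2Z_1)$. Its first derivatives contribute
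$$2(p_1+q_2)\operatorname{Re}Z_2+2(p_2-q_1)\operatorname{Re}Z_1=-2\varphi_1\operatorname{Re}Z_2+2\varphi_2\operatorname{Re}Z_1.$$
The three terms sum to zero. ∎

**Lemma 12.** *$\mathcal S>0$ wherever $0\le\omega\le\omega_*$ and (10) and (12) hold.*

*Proof.* Put $M=\sqrt{1+\mu^2}$ and $\nu=\arctan\mu>58.3^\circ$. Then $\mu s>c$, and
$$|\alpha_1\alpha_3|\,\mathcal S=Me^r\cos(\omega-\psi-\nu)+Me^{-r}\cos(\omega+\psi-\nu)+\frac{\cos(\psi+2\gamma)}{2(C-c)}. \tag{17}$$
This equals $A_1\cos\psi+A_2\sin\psi$, where $d=C-c$ and
$$A_1=2C(\mu s-c)+\frac{1-Cc}{2d^2},\qquad A_2=S\Big(2(s+\mu c)-\frac s{2d^2}\Big).$$

*The case $\psi\ge0$.* If $c\le0$, then $A_1\ge2C$, $A_2\ge-3.74S$ and $(S/C)\tan\psi<0.3$. So (17) is positive.

Let $c>0$. If $Cc\le1$, clearly $A_1>0$. If $Cc>1$, Lemma 3 gives $c\le0.82$, and
$$A_1\ge2(\mu s/c-1)-c^2/(8s^2)\ge0.261-0.257>0.$$
It remains to treat $A_2<0$. Then $d<\frac12$, and (12) gives $S\tan\psi\le0.34$. Hence
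$$2d^2(A_1+A_2\tan\psi)\ge1.36(s+\mu c)d^2-cd+s(s-0.34).$$
This quadratic in $d$ is positive, because $c^2/(s+\mu c)\le0.38<5.44\,s(s-0.34)$.

*The case $\psi<0$.* Now $h<\chi$. Put
$$\delta_1=90^\circ+\nu-(B+\chi)>0,\qquad \delta_2=\psi+2\gamma-90^\circ=B-\chi-2h-90^\circ.$$
If $\omega\ge\nu$, the first two terms of (17) are each positive. If $\omega<\nu$, their sum
$$2M[C\cos(\omega-\nu)\cos\psi+S\sin(\omega-\nu)\sin\psi]$$
is positive. So we may assume $\delta_2>0$. Then $\omega>90^\circ$, $\delta_1<60^\circ$, and
$$|\alpha_1|^2\mathcal S\ge M\sin\delta_1-\frac{\sin^22h}{s^2}\sin\delta_2\ge1.9\sin\delta_1-\frac{4h^2\delta_2}{0.2775}.$$
The third inequality of (10) gives both $\delta_2+2h\le7\delta_1$ and $\delta_2+\frac{15}4h\le50.5^\circ$. By the arithmetic–geometric mean inequality, the last term is at most $\min(184\delta_1^3,\,0.105)$, with angles in radians. This is less than $1.9\sin\delta_1$. ∎

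**Lemma 13.** *If $t_0$ is close to $0$ and $t_1$ is close to $1$, then $J>0$ on the boundary arcs of $\Sigma$ over $\Gamma_{t_0}$ and $\Gamma_{t_1}$.*

*Proof.* The tangent vector $dz(Y)$ has component $\frac15(H-iN)z$ along $\mathbb Cz$, and an orthogonal component of length $\frac15\Lambda|z|$. So its angle with $z$ is at most $K/\Lambda$. By (9), this is uniformly small on the two arcs.

An oriented Lagrangian plane of given phase is determined continuously by one unit vector in it. On the plane of phase $-\varphi$ that contains $z$,
$$J=\frac{(1+2C(\mu s-c))\cos\psi-2S(s+\mu c)\sin\psi}{2C-c}.$$
It suffices to bound this below by a positive constant on $\Gamma_0$ and $\Gamma_1$. On $\Gamma_0$ it equals $1$. On $\Gamma_1$,
$$2S(s+\mu c)\tan\psi\le1.27(1-\varrho^2)/\sqrt{1-4\varrho^2/9}.$$
This is less than $0.92$ for $C\le1.15$, less than $1.05$ for $C\le1.3$, and always at most $1.27$. Since $\mu s-c\ge0.107$ for $C\ge1.15$, the lower bound follows. ∎

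**Proposition 14.** *Fix such $t_0,t_1$, and put $J_-=\max(-J,0)$. For every $R_0$,*
$$\int_{\Sigma\cap\{|z|\le R_0,\ |\xi|\le R_0\}}\mathcal S\,J_-\,m\,dA\to0\qquad\text{as }L\to\infty.$$

*Proof.* The function $|J_0|$ is a positive solution of $\mathcal L|J_0|=0$. So $-\mathcal L$ is nonnegative on functions vanishing at the boundary, as in [FS]. Test it on $\eta J_-$, where $\eta$ vanishes at $|\xi|=L$. Lemmas 11 and 13 give
$$\int\eta^2\mathcal SJ_-\,m\,dA\le\int J_-^2|\nabla\eta|^2m\,dA.$$

Take $\eta=\eta_0(|z|/R)\,\eta_0(2|\xi|/L)$, where $\eta_0=1$ on $[0,1]$ and $\eta_0=0$ on $[2,\infty)$. The function $J$ is bounded, and $|\nabla\xi|\lesssim e^{|\xi|}/|z|$.

By Lemma 10, the set $\{|z|\le2R\}$ has measure $O(R^{5/3})$. A dyadic decomposition in $|z|$ bounds $\int|\nabla\xi|^2m\,dA$ by $O(R^3)$ on each unit $\xi$-interval of that set. So the right side is $O(R^{-1/3}+R^3/L)$. Since $\mathcal S>0$, we conclude by letting $L\to\infty$ and then $R\to\infty$. ∎

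## 7. Proof of Theorem 1

**Step 1: Lipschitz graphs over large balls.** Fix $t_1$ close to $1$. Let $t_0\to0$, and let $L\to\infty$ sufficiently fast. By Lemma 12 and Proposition 14, we obtain surfaces $\Sigma_j$ on which $J_-\to0$ in $L^1$, locally over $\mathcal C$.

By (13), $x=\operatorname{Re}z$ lies in $\mathcal C$, and $\alpha_k(x)\ge c_2|\alpha_k(z)|$ with $c_2=\cos89^\circ$. Let $\Omega=\mathcal C\cap B_{c_2R(t_1)}$. By Lemma 10, over each compact subset of $\Omega$ the surfaces $\Sigma_j$ are bounded, have bounded area, and eventually have no boundary.

Their projections to $\Omega$ have degree $\pm1$. Indeed, the map $(\log(\alpha_1(x)/\alpha_3(x)),\log|x|)$ stays within a bounded distance of $(\xi,\log|z|)$. The latter has degree $\pm1$ by parts 1 and 2 of Lemma 10.

A subsequence converges over $\Omega$ to an integral cycle $\mathcal T$. All these currents are calibrated by $\operatorname{Re}(e^fdz_1\wedge dz_2)$ for the weight $m$, so their weighted mass measures converge. By Reshetnyak's continuity theorem, almost every tangent plane of $\mathcal T$ is reduced Lagrangian with $J\ge0$. By (15), these planes are positively oriented graphs of symmetric matrices $A$, and $|A|$ is bounded by an absolute constant.

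Since the degree is $\pm1$, the current $\mathcal T$ is the multiplicity-one graph of a measurable map $y(x)$. Testing $\partial\mathcal T=0$ on the forms $\eta(x)y_i\,dx_k$ gives $Dy=A$ in the sense of distributions. So $y=Du$, with $D^2u$ bounded independently of $t_1$.

Extend $u$ invariantly to a ball in $\mathbb R^5$. The other three Hessian eigenvalues are $\tan\theta_k$, which are bounded by (13). The matrices with a repeated eigenvalue form a set of codimension two, so $Du$ extends across it as a Lipschitz map.

We obtain an invariant $C^{1,1}$ solution of (1) with $\Theta=0$ on $B_{c_2R(t_1)}$. Its Hessian bound is independent of $t_1$. Its reduced graph satisfies (13) and $0\le\omega\le t_1\omega_*$.

**Step 2: smoothness.** By (R) and invariance, $u$ is smooth away from $0$, and so is any tangent cone at $0$. Such a cone gives a geodesic graph with bounded slope and $0\le\omega\le t_1\omega_*$. By Lemma 5 this geodesic is $\Gamma_0$, so the cone is the plane $\mathbb R^5$ with multiplicity one. By Allard's theorem, $u$ is smooth. Invariance and (1) give $Du(0)=0$ and $D^2u(0)=0$.

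**Step 3: the entire solution.** Along the ray $x=(p,0)$, symmetry gives $\xi=0$. Also $\omega\to0$ as $p\to0$.

By (14) and $0\le G\le1$, the points of $\Sigma_j$ with $|\xi|\le1$ and $\omega\le\pi/2$ satisfy $|z|\le R_1$, for an absolute constant $R_1$. So for $t_1$ close to $1$, there is a first $p_1\in(0,R_1]$ on the ray at which $\omega=\pi/2$.

Replace $u$ by $p_1^{-2}(u(p_1x)-u(0))$ and let $t_1\to1$. The domains exhaust $\mathbb R^5$ and the Hessians are uniformly bounded. A subsequence therefore converges in $C^1_{\rm loc}$ to an invariant entire solution $u$ with bounded Hessian. Its reduced graph satisfies (13) and $0\le\omega\le\omega_*$. On the ray, $\omega\le\pi/2$ for $p\le1$, and $\omega=\pi/2$ at $p=1$.

As in Step 2, a tangent cone at $0$ corresponds to $\Gamma_0$ or $\Gamma_1$. It cannot correspond to $\Gamma_1$, because $\omega_*(0)>\pi/2$. So $u$ is smooth, and hence real-analytic.

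An invariant quadratic solution with $\Theta=0$ is constant. Our $u$ is not constant, since $\omega=\pi/2$ at $p=1$. Hence $u$ is not quadratic. ∎

## References

[BOS] A. Bhattacharya, G. Orriols, A. Skorobogatova, *Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs*, arXiv:2608.27324.

[D] Q. Ding, *Liouville type theorems and Hessian estimates for special Lagrangian equations*, arXiv:1912.00604.

[DG] B. Dimler, F. Gaia, *Special Lagrangians with multiple isolated singularities*, arXiv:2607.26302.

[FS] D. Fischer-Colbrie, R. Schoen, *The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature*, Comm. Pure Appl. Math. 33 (1980).

[G] B. Guan, *The Dirichlet problem for Monge–Ampère equations in non-convex domains and spacelike hypersurfaces of constant Gauss curvature*, Trans. Amer. Math. Soc. 350 (1998), 4955–4971.

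[HL] R. Harvey, H. B. Lawson, *Calibrated geometries*, Acta Math. 148 (1982).

[HsL] W.-Y. Hsiang, H. B. Lawson, *Minimal submanifolds of low cohomogeneity*, J. Differential Geom. 5 (1971).

[JX] J. Jost, Y. L. Xin, *A Bernstein theorem for special Lagrangian graphs*, Calc. Var. PDE 15 (2002).

[L] C. Li, *Nonpolynomial entire solutions of the special Lagrangian equation with critical phase*, arXiv:2611.34517.

[M] C. Mooney, *Bernstein theorems for nonlinear geometric PDEs*, arXiv:2407.11903.

[MSa] C. Mooney, O. Savin, *Non-$C^1$ solutions to the special Lagrangian equation*, Duke Math. J. 173 (2024).

[MSh] C. Mooney, R. Shankar, *Semi-convex viscosity solutions of the special Lagrangian equation*, arXiv:2510.17202.

[NTV] N. Nadirashvili, V. Tkachev, S. Vlăduţ, *A non-classical solution to a Hessian equation from Cartan isoparametric cubic*, Adv. Math. 231 (2012).

[NV] N. Nadirashvili, S. Vlăduţ, *Homogeneous solutions of fully nonlinear elliptic equations in four dimensions*, Comm. Pure Appl. Math. 66 (2013).

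[OY] W. J. Ogden, Y. Yuan, *A constant rank theorem for special Lagrangian equations*, arXiv:2405.18603.

[TW] M.-P. Tsui, M.-T. Wang, *A Bernstein type result for special Lagrangian submanifolds*, Math. Res. Lett. 9 (2002).

[W] M. Warren, *Nonpolynomial entire solutions to $\sigma_k$ equations*, Comm. PDE 41 (2016).

[WY] M. Warren, Y. Yuan, *A Liouville type theorem for special Lagrangian equations with constraints*, arXiv:0706.0699.

[Y1] Y. Yuan, *A Bernstein problem for special Lagrangian equations*, Invent. Math. 150 (2002).

[Y2] Y. Yuan, *Global solutions to special Lagrangian equations*, Proc. Amer. Math. Soc. 134 (2006).
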